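\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\jy}{\langle y\rangle}

\begin{document}

\title[Blow-up rates for the negative part of the pressure]{Blow-up rates for the negative part of the pressure in the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}
Seregin and \v{S}ver\'ak proved that the pressure $p$ of a finite energy Navier-Stokes flow in $\R^3$ cannot stay bounded from below at a first blow-up time $T$. We show that it must fall at the self-similar rate, up to a logarithmic factor:
$$\limsup_{t\uparrow T}\,(T-t)\,|\log(T-t)|^2\,\sup_{x}p_-(x,t)\geq c>0.$$
More generally, the solution stays regular under the one-sided scale-invariant condition
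$$p_-\in L^{r,\frac r2}_tL^s_x\quad\textrm{with}\quad\tfrac2r+\tfrac3s=2\quad\textrm{and any}\quad s\in(\tfrac32,\infty].$$
No further assumption is made on the velocity or on the positive part of the pressure. The proof has two ingredients: (i) an exact formula for the derivative of a weighted kinetic energy with respect to its length scale, and (ii) a differential inequality for this energy along a shrinking length scale, in which angular momentum and viscous dissipation together produce a damping term.

\section{Introduction}

We study the incompressible Navier-Stokes equations without external force,
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad\nabla\cdot u=0,\qquad u(\cdot,0)=u_0\in L^2(\R^3),
\end{equation}
in $\R^3\times(0,\infty)$. The pressure is normalized to vanish at spatial infinity, and $p_-:=\max\{-p,0\}$ is its negative part. The equations are invariant under the rescaling
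\begin{equation}\label{scaling}
(u,p)\mapsto\big(\mu u(\mu x,\mu^2t),\,\mu^2p(\mu x,\mu^2t)\big),\qquad\mu>0.
\end{equation}

Leray \cite{Leray} showed that if a solution first loses regularity at time $T$, then $\|u(\cdot,t)\|_{L^\infty}\geq c(T-t)^{-1/2}$. This is the rate predicted by \eqref{scaling}. The corresponding prediction for the pressure is $(T-t)^{-1}$. For the \emph{absolute value} of the pressure, regularity criteria with this scaling are well known. Berselli and Galdi \cite{BG} proved that there is no blow-up at $T$ if
\begin{equation}\label{serrin}
p\in L^r(0,T;L^s(\R^3)),\qquad\frac2r+\frac3s=2,\qquad s>\frac32.
\end{equation}
Related results include \cite{BdV,ChaeLee,Zhou,Struwe07}.

The two signs of the pressure do not play the same role. In a liquid it is low pressure that causes cavitation. Seregin and \v{S}ver\'ak \cite{SS} proved the striking fact that a \emph{lower} bound on $p$ is already enough for regularity. Their theorem allows an unbounded lower bound $p\geq-g$, provided that the local potentials
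$$\int_{B(x_0,R_0)}\frac{g(x,t)}{|x-x_0|}\,dx$$
are uniformly bounded and left-continuous in time. Since this hypothesis is uniform in time, it does not cover a bound $p\geq-(T-t)^{-\alpha}$ for any $\alpha>0$. Ne\v{c}as and Neustupa \cite{NN} obtained a local criterion that involves space-time integrability of $p_-$, but it also contains an assumption on the velocity. This leaves the following question.

\begin{itemize}
\item[]\textbf{(Q)} \textit{How fast must the infimum of the pressure tend to $-\infty$ at a blow-up time? In particular, does $p\geq-C(T-t)^{-\alpha}$ imply regularity for every $\alpha<1$? More generally, is there a one-sided scale-invariant criterion for every pair $(r,s)$ in \eqref{serrin}?}
\end{itemize}

We answer the second and third questions affirmatively, and obtain the rate predicted by scaling up to a logarithmic factor.

\subsection{Main Results}
The terms `regular on $(0,T)$' and `first blows up at $T$' are defined in Section \ref{sec:solutions}. Our first result is a blow-up rate.

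\begin{theorem}\label{thm:rate}
Let $s\in(\frac32,\infty]$ and $r\in[1,\infty)$ satisfy $\frac2r+\frac3s=2$. There is a constant $c_s>0$, depending only on $s$, with the following property. If a Leray-Hopf solution of \eqref{NS} first blows up at $T$, then
\begin{equation}\label{rates}
\limsup_{t\uparrow T}\,(T-t)\,|\log(T-t)|^2\,\|p_-(\cdot,t)\|_{L^s(\R^3)}^r\geq c_s.
\end{equation}
In particular, taking $s=\infty$, there are points $x_n\in\R^3$ and times $t_n\uparrow T$ such that
$$p(x_n,t_n)\leq-\frac{c}{(T-t_n)\,|\log(T-t_n)|^2},$$
where $c>0$ is a universal constant.
\end{theorem}

Our second result gives one-sided counterparts of \eqref{serrin}.

\begin{theorem}\label{thm:criteria}
Let $(r,s)$ be as in Theorem \ref{thm:rate}, and let $u$ be a Leray-Hopf solution of \eqref{NS} that is regular on $(0,T)$. Suppose that, for some $t_0\in(0,T)$, either
\begin{equation}\label{lorentzcrit}
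p_-\in L^{r,\frac r2}(t_0,T;L^s(\R^3))
\end{equation}
or
\begin{equation}\label{logcrit}
\int_{t_0}^T\|p_-(\cdot,t)\|_{L^s}^r\,\log\big(2+\|p_-(\cdot,t)\|_{L^s}\big)\,dt<\infty.
\end{equation}
Then $u$ does not blow up at $T$.
\end{theorem}

Condition \eqref{lorentzcrit} is invariant under \eqref{scaling}. Each of the two conditions contains the whole subcritical range $p_-\in L^{\tilde r}_tL^s_x$ with $\frac2{\tilde r}+\frac3s<2$.

Both theorems follow from a statement that involves only averages of the pressure. For $R>0$, let
\begin{equation}\label{paverage}
\bar p_R(x,t):=\frac{3R^2}{4\pi}\int_{\R^3}\frac{p(x+y,t)}{(R^2+|y|^2)^{5/2}}\,dy.
\end{equation}
The kernel in \eqref{paverage} has integral one.

\begin{theorem}\label{thm:general}
For every $\kappa\in(0,2]$ there is $c(\kappa)>0$ with the following property. Let $u$ be a Leray-Hopf solution of \eqref{NS} that first blows up at $T$. Let $t_0\in(0,T)$, and let $a:(t_0,T)\to[0,\infty)$ be a square integrable function such that
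\begin{equation}\label{hyp}
4\pi R^2\,\bar p_R(x,t)\geq-(a(t)R)^\kappa\qquad\textrm{for all }x\in\R^3,\ R>0,\ t\in(t_0,T).
\end{equation}
Then
\begin{equation}\label{loglog}
\liminf_{t\uparrow T}\ \frac1{\log|\log(T-t)|}\int_{t_0}^t\frac{a(\sigma)}{\sqrt{T-\sigma}}\,d\sigma\geq c(\kappa).
\end{equation}
\end{theorem}

\subsection{Strategy for Comparing Length Scales}
We work with the scale-invariant energy and angular momentum
\begin{equation}\label{eAdef}
e(x,R,t):=R^2\int_{\R^3}\frac{|u(x+y,t)|^2}{(R^2+|y|^2)^{3/2}}\,dy,\qquad
A(x,R,t):=R^2\int_{\R^3}\frac{|y\times u(x+y,t)|^2}{(R^2+|y|^2)^{5/2}}\,dy.
\end{equation}
They are linked by the following formula.

\begin{pro}\label{pro:mono}
Let $u$ be a Leray-Hopf solution that is regular on $(0,T)$. For all $x\in\R^3$, $R>0$ and $t\in(0,T)$,
\begin{equation}\label{mono}
R\,\partial_Re(x,R,t)=3A(x,R,t)+4\pi R^2\,\bar p_R(x,t).
\end{equation}
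\end{pro}

The idea of testing the pressure equation with radial functions, so that a lower bound on $p$ controls the scaled kinetic energy, is due to Seregin and \v{S}ver\'ak \cite{SS}, and \eqref{mono} is a variant of their identities. Its useful feature here is that the almost monotone quantity $e$ has a smooth weight and contains no pressure. Its time derivative is therefore given by the local energy identity.

\subsection{Strategy for the Proof of the Blow-up Rate (Theorem \ref{thm:general})}
Under \eqref{hyp}, formula \eqref{mono} compares the scale $R$ with smaller scales at a cost $(a(t)R)^\kappa$. As $a$ may be unbounded, no fixed $R$ will do. We let $R$ decrease with time, in the spirit of parabolic monotonicity formulas such as that of Struwe \cite{Struwe88}.

Suppose that $R$ is about $\Lambda\sqrt{T-t}$, that $a$ is about $\delta/\sqrt{T-t}$, and that $e\leq L$ with $L\geq1$. We show that when $T-t$ is divided by four, the bound $L$ increases by at most
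\begin{equation}\label{budget}
C\frac{L^2}{\Lambda^2}-c\frac L\Lambda+C(\delta\Lambda)^\kappa+C\delta^2L.
\end{equation}
The first term is the energy flux, and the last two come from the negative pressure. The second term is the gain. Shrinking the scale removes an amount $A$, and viscosity removes a weighted Dirichlet integral. For a divergence-free field these cannot both be small compared with $e$ (Lemma \ref{lem:coercive}).

With a suitable choice of $\Lambda$, the expression \eqref{budget} is at most $C\delta L-c$. Hence, unless the numbers $\delta$ accumulate as in \eqref{loglog}, the bound $L$ comes down to $1$, however large it was initially. After that the scaled energy tends to zero, which rules out blow-up.

\subsection{Final Remarks}
We do not remove the logarithm from \eqref{rates} or \eqref{logcrit}. In particular, we do not prove that $p_-\in L^1_tL^\infty_x$ implies regularity. Square integrability of $a$ only shows that the integral in \eqref{loglog} is $o(|\log(T-t)|^{1/2})$.

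Because \eqref{hyp} involves only averages, the space $L^s$ in Theorems \ref{thm:rate}-\ref{thm:criteria} can be replaced by the Morrey space with norm $\sup_{x,\rho}\rho^{\frac3s-3}\|f\|_{L^1(B(x,\rho))}$, which contains $L^{s,\infty}$. One only has to replace H\"older's inequality in Section \ref{sec:final} by a sum over dyadic annuli.

\section{Preliminaries}

\subsection{General Notation}
We write $B(x,\rho)$ for the open ball with center $x$ and radius $\rho$, and $\jy:=(1+|y|^2)^{1/2}$. Spatial integrals with no domain indicated are over $\R^3$, and repeated vector indices are summed. Unless stated otherwise, $C$ and $c$ are positive constants that depend at most on $\kappa$. Numbered constants keep their values.

In addition to \eqref{eAdef}, we use
\begin{gather*}
d(x,R,t):=R^4\int\frac{|\nabla u(x+y,t)|^2}{(R^2+|y|^2)^{3/2}}\,dy,\\
E(R,t):=\sup_{x\in\R^3}e(x,R,t),\qquad
F(R,t):=\sup_{x\in\R^3,\ 0<\rho\leq R}\ \frac1\rho\int_{B(x,\rho)}|u(y,t)|^2\,dy.
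\end{gather*}
All of these quantities are invariant under translations and under \eqref{scaling}.

\subsection{Lorentz Spaces}
Let $G^*$ be the decreasing rearrangement of a measurable function $G\geq0$ on an interval. For $r\in[1,\infty)$ and $m\in(0,\infty)$, we say that $G\in L^{r,m}$ if
$$\int_0^\infty\big(\sigma^{1/r}G^*(\sigma)\big)^m\,\frac{d\sigma}\sigma<\infty.$$
Condition \eqref{lorentzcrit} means that $t\mapsto\|p_-(\cdot,t)\|_{L^s}$ belongs to $L^{r,r/2}(t_0,T)$. We need two standard facts. First, $L^{r,r/2}\subset L^{r,r}=L^r$. Second, the Hardy-Littlewood rearrangement inequality gives
\begin{equation}\label{HL}
\int_{t_0}^T\frac{G(t)^{r/2}}{\sqrt{T-t}}\,dt\leq\int_0^\infty\frac{G^*(\sigma)^{r/2}}{\sqrt\sigma}\,d\sigma=\int_0^\infty\big(\sigma^{1/r}G^*(\sigma)\big)^{r/2}\,\frac{d\sigma}\sigma.
\end{equation}

\subsection{Solution Classes and Continuation}\label{sec:solutions}
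A \emph{Leray-Hopf solution} is a weak solution of \eqref{NS} that is weakly continuous in $L^2$, has $\nabla u\in L^2_{t,x}$, and satisfies the energy inequality. We call it \emph{regular on $(0,T)$} if $u\in L^\infty_{\rm loc}((0,T);L^\infty(\R^3))$. It \emph{first blows up at $T<\infty$} if, in addition, $\limsup_{t\uparrow T}\|u(\cdot,t)\|_{L^\infty}=\infty$.

We use the following classical facts (see \cite{Leray,LR}). If $u$ is regular on $(0,T)$, then $u\in C^1((0,T);H^m(\R^3))$ for every $m$. The pressure is $p=\mathcal R_i\mathcal R_j(u_iu_j)$, where $\mathcal R_i$ are the Riesz transforms. For $0<t_*<t<T$,
\begin{equation}\label{duhamel}
u(t)=\exp((t-t_*)\Delta)u(t_*)-\int_{t_*}^t\mathcal K_{t-\sigma}*(u\otimes u)(\sigma)\,d\sigma,\qquad|\mathcal K_t(y)|\leq\frac C{(\sqrt t+|y|)^4}.
\end{equation}

The next lemma belongs to the small data theory in Morrey spaces of Kato \cite{Kato} and Taylor \cite{Taylor}. We include a proof of the form that we need.

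\begin{lemma}\label{lem:small}
There is a universal $\varepsilon_*>0$ with the following property. Let $u$ be regular on $(0,T)$. If $F(R,t_*)\leq\varepsilon_*$ for some $t_*\in(0,T)$ and some $R\geq\sqrt{T-t_*}$, then $u$ does not blow up at $T$.
\end{lemma}

\begin{proof}
Shift time so that $t_*=0$, and hence $T\leq R^2$. Put
$$\|f\|_*^2:=\sup_{x,\ \rho\leq R}\frac1\rho\int_{B(x,\rho)}|f|^2,\qquad Z(t):=\sup_{0<\sigma\leq t}\big(\|u(\sigma)\|_*+\sqrt\sigma\,\|u(\sigma)\|_{L^\infty}\big).$$
The function $Z$ is finite and continuous on $(0,T)$, and $Z(0+)\leq\sqrt{\varepsilon_*}$. The norm $\|\cdot\|_*$ is translation invariant and $\|\mathcal K_t\|_{L^1}\leq Ct^{-1/2}$. So \eqref{duhamel} gives
$$\|u(t)\|_*\leq\sqrt{\varepsilon_*}+CZ(t)^2\int_0^t\frac{d\sigma}{\sqrt{(t-\sigma)\sigma}}\leq\sqrt{\varepsilon_*}+CZ(t)^2.$$
Covering $\R^3$ by a lattice of balls of radius $\sqrt t\leq R$, we find that
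$$\|\exp(t\Delta)f\|_{L^\infty}\leq Ct^{-1/2}\|f\|_*,\qquad\sup_x\int\frac{|f(x+y)|^2}{(\sqrt t+|y|)^4}\,dy\leq Ct^{-3/2}\|f\|_*^2.$$
In \eqref{duhamel}, use the second of these bounds for $\sigma<t/2$ and the $L^1$ bound on $\mathcal K_{t-\sigma}$ for $\sigma>t/2$. This gives $\sqrt t\,\|u(t)\|_{L^\infty}\leq C\sqrt{\varepsilon_*}+CZ(t)^2$. Thus $Z\leq C\sqrt{\varepsilon_*}+CZ^2$ on $(0,T)$. If $\varepsilon_*$ is small, continuity shows that $Z$ is bounded on $(0,T)$.
\end{proof}

\section{Proof of the monotonicity formula (Proposition \ref{pro:mono}) and two consequences}

\begin{proof}[Proof of Proposition \ref{pro:mono}]
By translation and scaling we may take $x=0$ and $R=1$. We test $-\Delta p=\partial_i\partial_j(u_iu_j)$ with $\Psi=\jy^{-1}$. This is allowed because $u,p\in L^2$: cutting $\Psi$ off at radius $N$ changes its second derivatives only on $\{|y|\geq N\}$, and there by $O(|y|^{-3})$. We have
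$$\partial_i\partial_j\Psi=-\delta_{ij}\jy^{-3}+3y_iy_j\jy^{-5},\qquad\Delta\Psi=-3\jy^{-5}.$$
Using $(u\cdot y)^2=|u|^2|y|^2-|y\times u|^2$, we obtain
$$3\int\frac p{\jy^5}=\int\frac{3(u\cdot y)^2-(1+|y|^2)|u|^2}{\jy^5}=\int\frac{(2|y|^2-1)|u|^2}{\jy^5}-3A.$$
The left-hand side equals $4\pi\bar p_1$. Differentiating the weight in \eqref{eAdef} gives
\begin{equation}\label{direct}
\partial_Re\big|_{R=1}=2e-3\int\frac{|u|^2}{\jy^5}=\int\frac{(2|y|^2-1)|u|^2}{\jy^5}.
\end{equation}
Together these identities prove \eqref{mono}.
\end{proof}

From here to the end of Section \ref{sec:iteration}, $u$ is regular on $(0,T)$, the function $a$ is square integrable, \eqref{hyp} holds, and all times lie in $(t_0,T)$. Define
\begin{equation}\label{qdef}
q(x,R,t):=R\,\partial_Re(x,R,t)+(a(t)R)^\kappa.
\end{equation}
By \eqref{hyp} and \eqref{mono},
\begin{equation}\label{qpos}
q\geq3A\geq0.
\end{equation}

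\begin{lemma}\label{lem:morrey}
We have $F(R,t)\leq C\big(E(R,t)+(a(t)R)^\kappa\big)$.
\end{lemma}

\begin{proof}
Let $0<\rho\leq R$. Integrating the inequality $q\geq0$ over the scales between $\rho$ and $R$ gives
$$e(x,\rho,t)\leq e(x,R,t)+\kappa^{-1}(a(t)R)^\kappa.$$
It remains to note that $\rho^{-1}\int_{B(x,\rho)}|u|^2\leq2^{3/2}e(x,\rho,t)$.
\end{proof}

The next lemma is the source of the damping. Its proof pairs $\omega\times u$, where $\omega=\nabla\times u$, with a radial vector field. Identities of this kind are used for Beltrami flows by Chae and Constantin \cite{CC}.

\begin{lemma}\label{lem:coercive}
There is a universal $c_1>0$ such that, at every $(x,R,t)$ and for every $\lambda\geq1$,
$$d+\lambda^2q\geq c_1\lambda e.$$
\end{lemma}

\begin{proof}
Again take $x=0$ and $R=1$. Since $u$ is divergence-free, $\omega\times u=\nabla\cdot(u\otimes u)-\frac12\nabla|u|^2$. Let $X=\jy^{-4}y$, so that $\partial_iX_j=\delta_{ij}\jy^{-4}-4y_iy_j\jy^{-6}$. Integration by parts gives
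\begin{align*}
\int\frac{\omega\cdot(u\times y)}{\jy^4}&=\int\Big(\frac12|u|^2\,\nabla\cdot X-u_iu_j\partial_iX_j\Big)\\
&=\frac12\int\frac{|u|^2}{\jy^4}+2\int\frac{|y|^2|u|^2}{\jy^6}-4\int\frac{|y\times u|^2}{\jy^6}.
\end{align*}
By the Cauchy-Schwarz inequality and $|\omega|^2\leq2|\nabla u|^2$, the left-hand side is at most $\sqrt{2dA}$. Therefore
$$\int\frac{|u|^2}{\jy^4}\leq8A+2\sqrt{2dA}.$$
Now \eqref{direct}, \eqref{qdef} and \eqref{qpos} give
$$2e\leq q+3\int\frac{|u|^2}{\jy^4}\leq C\big(q+\sqrt{qd}\,\big).$$
Finally, $\lambda q+\lambda\sqrt{qd}\leq2(\lambda^2q+d)$ for $\lambda\geq1$.
\end{proof}

\section{The energy inequality along a shrinking length scale}

The aim of this section is the following proposition.

\begin{pro}\label{pro:ode}
Let $R=R(t)$ be positive, Lipschitz and nonincreasing on a compact interval $I\subset(t_0,T)$. Put $\lambda:=(-RR')^{1/2}$, and assume that for almost every $t$ either $\lambda=0$ or $\lambda\geq1$. Then, for every $x\in\R^3$, the function $\psi(t):=e(x,R(t),t)$ satisfies
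\begin{equation}\label{ode}
\psi'\leq\Big(C_1\frac{1+E(R(t),t)}{R^2}+C_1a^2-c_1\frac\lambda{R^2}\Big)\psi+\frac{\lambda^2}{R^2}(aR)^\kappa
\end{equation}
almost everywhere in $I$. Here $C_1$ depends only on $\kappa$.
\end{pro}

We first prove three lemmas that control the energy flux. The first uses Hedberg's pointwise method \cite{Hedberg}.

\begin{lemma}\label{lem:L4}
At any fixed time, with $F=F(1,t)$,
$$\int\frac{|u|^4}{\jy^4}\leq CF\int\frac{|\nabla u|^2+|u|^2}{\jy^4}.$$
\end{lemma}

\begin{proof}
We may assume that $F>0$. Let $m(y)$ be the supremum of the averages of $|\nabla u|$ over the balls $B(y,\rho)$ with $\rho\leq1$. For such $\rho$, the mean of $u$ over $B(y,\rho)$ has modulus at most $C\sqrt F/\rho$. It differs from $u(y)$ by at most
$$C\int_{B(y,\rho)}\frac{|\nabla u(z)|}{|z-y|^2}\,dz\leq C\rho\,m(y).$$
Hence $|u(y)|\leq C(\sqrt F/\rho+\rho\,m(y))$.

If $m(y)\geq\sqrt F$, take $\rho^2=\sqrt F/m(y)$ to get $|u(y)|^2\leq C\sqrt F\,m(y)$. Otherwise take $\rho=1$ to get $|u(y)|\leq C\sqrt F$. In both cases
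$$|u(y)|^2\leq C\sqrt F\,\big(m(y)+|u(y)|\big).$$
The weight $\jy$ varies by a bounded factor on unit balls. So $\jy^{-2}m$ is bounded by a constant times the Hardy-Littlewood maximal function of $\jy^{-2}|\nabla u|$. The lemma follows from the maximal inequality in $L^2$.
\end{proof}

\begin{lemma}\label{lem:CZ}
At any fixed time there is a number $p_0$ such that
$$\int\frac{|p-p_0|^2}{\jy^4}\leq C\int\frac{|u|^4}{\jy^4}.$$
\end{lemma}

\begin{proof}
Let $S_0=B(0,2)$ and $S_n=\{2^n\leq|y|<2^{n+1}\}$ for $n\geq1$. Put
$$p^{(n)}:=\mathcal R_i\mathcal R_j(\mathbf 1_{S_n}u_iu_j),\qquad h_n:=\big\||u|^2\big\|_{L^2(S_n)}.$$
Let $m_0=0$, and $m_n=p^{(n)}(0)$ for $n\geq1$. The kernel of $\mathcal R_i\mathcal R_j$ is $O(|y|^{-3})$, so $|m_n|\leq C2^{-3n/2}h_n$. In particular $p_0:=\sum_nm_n$ converges.

If $l\geq n-1$, the $L^2$ boundedness of the Riesz transforms gives
$$\|p^{(n)}-m_n\|_{L^2(S_l)}\leq C2^{3(l-n)/2}h_n.$$
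If $l\leq n-2$, the bound $O(|y|^{-4})$ for the gradient of the kernel gives $|p^{(n)}-m_n|\leq C2^l2^{-5n/2}h_n$ on $S_l$, and so
$$\|p^{(n)}-m_n\|_{L^2(S_l)}\leq C2^{5(l-n)/2}h_n.$$
Summing over $n$, we get
$$2^{-2l}\|p-p_0\|_{L^2(S_l)}\leq C\sum_{n\geq0}2^{-|l-n|/2}\,2^{-2n}h_n.$$
Young's inequality for convolutions in $\ell^2$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:time}
At every $(x,R,t)$,
$$R^2\,\partial_te\leq-d+C\big(1+F(R,t)\big)\,e.$$
\end{lemma}

\begin{proof}
Take $x=0$ and $R=1$, and let $\phi=\jy^{-3}$. Since $\int u\cdot\nabla\phi=0$, the local energy identity can be written as
$$\partial_te=-2d+\int|u|^2\Delta\phi+\int\big(|u|^2+2(p-p_0)\big)\,u\cdot\nabla\phi.$$
We have $|\Delta\phi|\leq C\phi$ and $|\nabla\phi|\leq3\jy^{-4}$. By the Cauchy-Schwarz inequality and Lemmas \ref{lem:L4}-\ref{lem:CZ}, the last integral is at most
$$C\Big(\int\frac{|u|^4}{\jy^4}\Big)^{1/2}\Big(\int\frac{|u|^2}{\jy^4}\Big)^{1/2}\leq C\sqrt{F(d+e)}\,\sqrt e\leq d+e+CFe.\qedhere$$
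\end{proof}

\subsection{Proof of Proposition \ref{pro:ode}}
\begin{proof}
The function $e$ is $C^1$ in $(R,t)$, so $\psi$ is Lipschitz on $I$. By the chain rule, \eqref{qdef} and Lemma \ref{lem:time},
$$R^2\psi'=R^2\partial_te-\lambda^2R\,\partial_Re\leq C(1+F)\psi-(d+\lambda^2q)+\lambda^2(aR)^\kappa.$$
We have $d+\lambda^2q\geq c_1\lambda\psi$. This is trivial when $\lambda=0$, and is Lemma \ref{lem:coercive} when $\lambda\geq1$. Since $\kappa\leq2$, Lemma \ref{lem:morrey} gives $F\leq C(E+1+a^2R^2)$. Dividing by $R^2$ yields \eqref{ode}.
\end{proof}

\section{Proof of the double logarithmic lower bound (Theorem \ref{thm:general})}\label{sec:iteration}

Fix an integer $k_*\geq1$ with $T-4^{-k_*}>t_0$. For $k\geq k_*$, define
$$t_k:=T-4^{-k},\qquad I_k:=[t_k,t_{k+1}],\qquad\delta_k:=2^k\int_{I_k}a\,dt,\qquad\beta_k:=\int_{I_k}a^2\,dt.$$
Then
\begin{equation}\label{deltabeta}
\sum_k\beta_k<\infty,\qquad\delta_k\leq\sqrt{\beta_k}\to0,\qquad\delta_k\leq\int_{I_k}\frac{a(t)}{\sqrt{T-t}}\,dt.
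\end{equation}

\subsection{The Estimate on One Time Interval}

\begin{pro}\label{pro:step}
There are $C_2\geq1$ and $c_2\in(0,1]$, depending only on $\kappa$, with the following property. Let $k\geq k_*$, $L\geq0$, $\Lambda\geq2$ and $\Lambda'\in[\frac23\Lambda,\frac32\Lambda]$. Suppose that
\begin{equation}\label{stephyp}
E(2^{-k}\Lambda,t_k)\leq L,\qquad(\delta_k\Lambda)^\kappa\leq1+L,\qquad\frac{1+L}{\Lambda^2}+\beta_k\leq c_2.
\end{equation}
Then
\begin{equation}\label{step}
E(2^{-k-1}\Lambda',t_{k+1})\leq L\exp\Big(C_2\frac{1+L}{\Lambda^2}+C_2\beta_k-\frac{c_2}\Lambda\Big)+C_2(\delta_k\Lambda)^\kappa.
\end{equation}
Moreover, there is a time $t\in I_k$ at which
\begin{equation}\label{goodtime}
F(2^{-k-1}\Lambda',t)\leq C_2\big(L+(\delta_k\Lambda)^\kappa\big).
\end{equation}
\end{pro}

\begin{proof}
We shrink the scale only at times when $a$ is not much larger than its mean. Let
$$J:=\{t\in I_k:a(t)\leq4\cdot2^k\delta_k\}.$$
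Since $|I_k|=\frac34\,4^{-k}$, Chebyshev's inequality gives $\frac12\,4^{-k}\leq|J|\leq\frac34\,4^{-k}$.

Put $R_0=2^{-k}\Lambda$ and $R_1=2^{-k-1}\Lambda'$, so that $\frac13\leq R_1/R_0\leq\frac34$. Define $R(t)>0$ on $I_k$ by
$$R(t)^2:=R_0^2-(R_0^2-R_1^2)\,\frac{|J\cap[t_k,t]|}{|J|}.$$
Then $R(t_k)=R_0$ and $R(t_{k+1})=R_1$. Almost everywhere outside $J$ we have $\lambda=0$. Almost everywhere in $J$,
$$\lambda^2=\frac{R_0^2-R_1^2}{2|J|}\geq\frac7{24}\Lambda^2,\qquad\textrm{so that}\qquad\lambda\geq\frac\Lambda2\geq1.$$
Hence Proposition \ref{pro:ode} applies. Its coefficients satisfy
\begin{equation}\label{coeff}
\int_{I_k}\frac{dt}{R^2}\leq\frac9{\Lambda^2},\qquad\int_{I_k}\frac\lambda{R^2}\,dt\geq\frac1{4\Lambda}.
\end{equation}
On $J$ we have $aR\leq4\delta_k\Lambda$. As $\lambda^2/R^2=-R'/R$, it follows that
\begin{equation}\label{source}
\int_{I_k}\frac{\lambda^2}{R^2}(aR)^\kappa\,dt\leq(4\delta_k\Lambda)^\kappa\log3\leq S,\qquad\textrm{where }S:=18(\delta_k\Lambda)^\kappa.
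\end{equation}

The function $\mathcal E(t):=E(R(t),t)$ is continuous on $I_k$, because $u\in C(I_k;L^2)$. Suppose that $\mathcal E\leq40(1+L)$ on an interval $[t_k,t']\subset I_k$. By \eqref{coeff}, the two positive coefficients of $\psi$ in \eqref{ode} have total integral over $[t_k,t']$ at most
$$h:=C\Big(\frac{1+L}{\Lambda^2}+\beta_k\Big).$$
Choose $c_2\leq\min\{1,c_1/4\}$ so small that \eqref{stephyp} implies $h\leq\log2$. Apply Gronwall's inequality to \eqref{ode} for each $x$, and take the supremum over $x$. Using \eqref{stephyp} and \eqref{source}, we obtain
\begin{equation}\label{boot}
\mathcal E\leq2(L+S)\leq38(1+L)\qquad\textrm{on }[t_k,t'].
\end{equation}
By continuity, \eqref{boot} holds on all of $I_k$.

We apply Gronwall's inequality once more, now keeping the negative coefficient in \eqref{ode}. By \eqref{coeff},
$$\mathcal E(t_{k+1})\leq L\exp\Big(h-\frac{c_1}{4\Lambda}\Big)+2S,$$
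which gives \eqref{step}. Finally, for any $t\in J$, Lemma \ref{lem:morrey} and \eqref{boot} give
$$F(R_1,t)\leq F(R(t),t)\leq C\big(2(L+S)+(4\delta_k\Lambda)^\kappa\big).$$
This proves \eqref{goodtime}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
\begin{proof}
{\bf Step 1: a slowly varying majorant.}
Proposition \ref{pro:step} only allows $\Lambda$ to change slowly. We therefore replace $\delta_k$ by a majorant, in the manner of frequency envelopes \cite{Tao}. For $k\geq k_*$, let
$$\gamma_k:=2^{-k}+\sum_{j\geq k_*}2^{-|k-j|}\delta_j,\qquad\theta_k:=\gamma_k+\beta_k.$$
Then $\delta_k\leq\gamma_k$ and $\frac12\leq\gamma_{k+1}/\gamma_k\leq2$. By \eqref{deltabeta}, $\theta_k\to0$ and
\begin{equation}\label{envelope}
\sum_{k=k_*}^{n-1}\theta_k\leq3\sum_{k=k_*}^{n-1}\delta_k+O(1)\leq3\int_{t_0}^{t_n}\frac{a(t)}{\sqrt{T-t}}\,dt+O(1).
\end{equation}
Here and below, $O(1)$ denotes a quantity that may depend on $u$ and $a$ but is bounded as $n\to\infty$.

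\medskip
{\bf Step 2: choice of the scales.}
Set
$$K:=\frac{4C_2}{c_2}\geq4,\qquad b:=\frac{c_2}{2K}=\frac{2C_2}{K^2}\leq\frac18.$$
Since $0<\kappa/2\leq1$, there is $C_3\geq4C_2$, depending only on $\kappa$, such that
\begin{equation}\label{young}
C_2\,\xi^{\kappa/2}\leq\frac b4+(C_3-4C_2)\,\xi\qquad\textrm{for all }\xi\geq0.
\end{equation}
Choose $k_0\geq k_*$ so large that
\begin{equation}\label{k0}
C_3\theta_k\leq\frac b4\quad\textrm{and}\quad\gamma_k\leq K^{-2}\qquad\textrm{for all }k\geq k_0.
\end{equation}
Let $L_{k_0}:=\max\{1,2^{k_0}\|u_0\|_{L^2}^2\}$. For $k\geq k_0$, define
\begin{equation}\label{recursion}
L_{k+1}:=\max\Big\{1,\ (1+C_3\theta_k)L_k-\frac b4\Big\},\qquad\Lambda_k:=\min\Big\{KL_k,\ \sqrt{L_k/\gamma_k}\Big\}.
\end{equation}
By \eqref{k0}, we have $\Lambda_k\geq K$ and $\frac{31}{32}\leq L_{k+1}/L_k\leq\frac{33}{32}$. Consequently
$$\frac23\leq\sqrt{\frac{31}{64}}\leq\frac{\Lambda_{k+1}}{\Lambda_k}\leq\sqrt{\frac{33}{16}}\leq\frac32.$$

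\medskip
{\bf Step 3: induction.}
We claim that
\begin{equation}\label{claim}
E_k:=E(2^{-k}\Lambda_k,t_k)\leq L_k\qquad\textrm{for all }k\geq k_0.
\end{equation}
For $k=k_0$ this follows from $E(R,t)\leq R^{-1}\|u_0\|_{L^2}^2$. Assume it for some $k$. The definition of $\Lambda_k$ gives
\begin{equation}\label{Lambdafacts}
(\delta_k\Lambda_k)^\kappa\leq(\gamma_kL_k)^{\kappa/2}\leq L_k,\qquad
\frac{1+L_k}{\Lambda_k^2}\leq\frac2{K^2L_k}+2\gamma_k,\qquad
\frac1{\Lambda_k}\geq\frac1{KL_k}.
\end{equation}
Also $2K^{-2}+2\theta_k\leq2b\leq c_2$. So \eqref{stephyp} holds with $L=L_k$ and $\Lambda=\Lambda_k$, and we may take $\Lambda'=\Lambda_{k+1}$. By \eqref{Lambdafacts}, the exponent in \eqref{step} is at most
$$\frac{2C_2}{K^2L_k}+2C_2\theta_k-\frac{c_2}{KL_k}=-\frac b{L_k}+2C_2\theta_k.$$
For $\xi\in[0,1]$ we have $\exp(-\xi)\leq1-\xi/2$ and $\exp(\xi)\leq1+2\xi$. Together with \eqref{young}, this gives
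$$E_{k+1}\leq\Big(L_k-\frac b2\Big)(1+4C_2\theta_k)+C_2(\gamma_kL_k)^{\kappa/2}\leq(1+C_3\theta_k)L_k-\frac b4\leq L_{k+1}.$$
This proves \eqref{claim}.

\medskip
{\bf Step 4: blow-up forces $L_k>1$ for all $k\geq k_0$.}
Suppose that $L_{k_1}=1$ for some $k_1\geq k_0$. By \eqref{k0} and \eqref{recursion}, we then have $L_k=1$ and $\Lambda_k=K$ for all $k\geq k_1$. For these $k$, we have $E_k\leq1$ and $(K\delta_k)^\kappa\leq1$. So Proposition \ref{pro:step} applies with $L=E_k$ and $\Lambda=\Lambda'=K$. The exponent in \eqref{step} is now at most $-b+C_2\beta_k\leq-b/2$, and hence
$$E_{k+1}\leq\exp(-b/2)\,E_k+C_2(K\delta_k)^\kappa.$$
Since $\delta_k\to0$, it follows that $E_k\to0$. By \eqref{goodtime}, for large $k$ there is $t_*\in I_k$ with $F(2^{-k-1}K,t_*)\leq\varepsilon_*$. But $2^{-k-1}K\geq2^{-k}\geq\sqrt{T-t_*}$. Lemma \ref{lem:small} then shows that $u$ does not blow up at $T$, contrary to assumption.

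\medskip
{\bf Step 5: conclusion.}
By Step 4, $L_{k+1}=(1+C_3\theta_k)L_k-b/4$ for all $k\geq k_0$. Let $\Pi_n:=\prod_{k=k_0}^{n-1}(1+C_3\theta_k)$, which is nondecreasing in $n$. Dividing the recursion by $\Pi_{k+1}$ and summing, we obtain
$$0<\frac{L_n}{\Pi_n}=L_{k_0}-\frac b4\sum_{k=k_0+1}^n\frac1{\Pi_k}\leq L_{k_0}-\frac{b\,(n-k_0)}{4\,\Pi_n}.$$
Thus $\log\Pi_n\geq\log n-O(1)$. On the other hand, $\log\Pi_n\leq C_3\sum_{k=k_0}^{n-1}\theta_k$. By \eqref{envelope},
$$\int_{t_0}^{t_n}\frac{a(t)}{\sqrt{T-t}}\,dt\geq\frac{\log n}{3C_3}-O(1).$$
For $t\in I_n$ we have $t\geq t_n$ and $\log|\log(T-t)|=\log n+O(1)$. This proves \eqref{loglog} with $c(\kappa)=1/(3C_3)$.
\end{proof}

\section{Proof of the blow-up rate and the regularity criteria (Theorems \ref{thm:rate}-\ref{thm:criteria})}\label{sec:final}

Let
$$G(t):=\|p_-(\cdot,t)\|_{L^s},\qquad\kappa:=2-\frac3s=\frac2r\in(0,2],\qquad a(t):=(4\pi G(t))^{r/2}.$$
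The function $G$ is finite and continuous on $(0,T)$. The kernel in \eqref{paverage} is positive, has integral one, and is bounded by $R^{-3}$. H\"older's inequality therefore gives $\bar p_R\geq-R^{-3/s}G(t)$, that is,
$$4\pi R^2\,\bar p_R(x,t)\geq-4\pi G(t)R^\kappa=-(a(t)R)^\kappa.$$
So \eqref{hyp} holds. Moreover, $a$ is square integrable on $(t_0,T)$ exactly when $G\in L^r(t_0,T)$. In both proofs below we may increase $t_0$, and we assume that $T-t_0\leq\frac1{10}$.

\subsection{Proof of Theorem \ref{thm:rate}}
\begin{proof}
We may assume that the upper limit in \eqref{rates} is finite. Let $M$ be any larger number. If $t_0$ is close enough to $T$, then
$$a(t)\leq\frac{(4\pi)^{r/2}\sqrt M}{\sqrt{T-t}\,|\log(T-t)|}\qquad\textrm{for }t\in(t_0,T).$$
The right-hand side is square integrable on $(t_0,T)$, and
$$\int_{t_0}^t\frac{a(\sigma)}{\sqrt{T-\sigma}}\,d\sigma\leq(4\pi)^{r/2}\sqrt M\,\log|\log(T-t)|.$$
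Theorem \ref{thm:general} gives $M\geq(4\pi)^{-r}c(\kappa)^2=:c_s$. This proves \eqref{rates}. The last assertion of the theorem is the case $(r,s)=(1,\infty)$, with $c=c_\infty/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:criteria}}
\begin{proof}
Either hypothesis implies that $G\in L^r(t_0,T)$. By Theorem \ref{thm:general}, it suffices to show that
\begin{equation}\label{goal}
\int_{t_0}^t\frac{a(\sigma)}{\sqrt{T-\sigma}}\,d\sigma=o\big(\log|\log(T-t)|\big)\qquad\textrm{as }t\uparrow T.
\end{equation}

{\bf Case I: \eqref{lorentzcrit} holds.} By \eqref{HL}, the integral in \eqref{goal} is bounded.

{\bf Case II: \eqref{logcrit} holds.} Then $a^2\log(2+a)$ is integrable on $(t_0,T)$. Separating the cases $a(\sigma)\leq(T-\sigma)^{-1/4}$ and $a(\sigma)>(T-\sigma)^{-1/4}$, we see that
$$a(\sigma)^2\,|\log(T-\sigma)|\leq\frac{|\log(T-\sigma)|}{\sqrt{T-\sigma}}+4a(\sigma)^2\log(2+a(\sigma)).$$
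So the left-hand side is also integrable. By the Cauchy-Schwarz inequality,
$$\int_{t_0}^t\frac{a(\sigma)}{\sqrt{T-\sigma}}\,d\sigma\leq\Big(\int_{t_0}^Ta(\sigma)^2\,|\log(T-\sigma)|\,d\sigma\Big)^{1/2}\big(\log|\log(T-t)|\big)^{1/2}.$$
This gives \eqref{goal}.
\end{proof}

\end{document}
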